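\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\uE}{\underline{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SP}{SP}

\begin{document}
\title{Finite-dimensional models for groups}
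\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a torsion-free group has finite cohomological dimension if it is of type $FP_\infty$ and has finite rational cohomological dimension, or if it acts freely on a finite-dimensional complex with finitely generated homology. The first criterion replaces the hierarchical hypothesis in Kropholler's finiteness theorem by a necessary condition. The second proves Talelli's conjecture that torsion-free groups with periodic cohomology have finite cohomological dimension. For groups with bounded torsion, both criteria yield finite-dimensional classifying spaces for proper actions. As an application, a group with a coarse $\cZ$-boundary acts properly on a finite-dimensional contractible complex exactly when its rational cohomological dimension is finite. The proofs rest on two nonlinear operations on symmetric products.
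\end{abstract}
\maketitle

A group can look finite-dimensional, coarsely or homologically, without coming equipped with an action on any finite-dimensional contractible space. This paper develops a method for producing such actions. For torsion-free groups the outcome is the following.

\begin{theorem}\label{Th: primary}
A torsion-free group $G$ has a finite-dimensional $K(G,1)$ if either
\begin{enumerate}
\item $G$ is of type $FP_\infty$ and $\cd_\QQ G<\infty$, or
\item $G$ acts freely and cellularly on a nonempty finite-dimensional CW complex whose integral homology is finitely generated.
\end{enumerate}
\end{theorem}

\noindent Part (1) reduces to a rational question the problem of whether a torsion-free group quasi-isometric to a Type F group is finite-dimensional, and it solves that problem for amenable groups and for groups with a common geometric model. Part (2), applied to homotopy spheres, is a conjecture of Talelli. It implies, for instance, that a torsion-free group acting freely and properly on $S^m\times\RR^n$ has cohomological dimension at most $n$.

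\section{Introduction}

A $\cZ$-structure on a group $G$, in the sense of Bestvina \cite{Bes96} and Dranishnikov \cite{Dra06}, consists of a geometric action of $G$ on an absolute retract (AR) $X$ and a suitably controlled compactification $\overline X=X\sqcup Z$. Guilbault and Moran \cite{GuMo23} replaced the action by a coarse equivalence $G\to X$. The resulting \emph{coarse $\cZ$-structures} pass freely between quasi-isometric groups, and one of them can be promoted to a $\cZ$-structure as soon as $G$ acts geometrically on some AR. They ask whether the existence of such an action is a quasi-isometry invariant \cite[Question 2]{GuMo23}. For torsion-free groups, the first difficulty has nothing to do with cocompactness.\medskip

\noindent\textbf{Question A.} \emph{Suppose a torsion-free group $G$ is quasi-isometric to a group with a finite classifying space. Is $\cd G$ finite?}\medskip

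\noindent When the quasi-isometry is the inclusion of a finite index subgroup, the answer is yes by a theorem of Serre \cite{Ser71}. The invariance theorems of Gersten \cite{Ger93} and Sauer \cite{Sau06} identify $\cd G$ only after it is known to be finite. For amenable groups Sauer needs no such assumption, but he must then use rational coefficients.

The same difficulty arises in two older problems.

\begin{itemize}
\item Kropholler \cite{Kro93} proved that torsion-free $FP_\infty$ groups in his class $\mathbf H\mathfrak F$ of hierarchically decomposable groups have finite cohomological dimension. Kropholler and Mislin \cite{KrMi98} showed that every $FP_\infty$ group in $\mathbf H\mathfrak F$ has a finite-dimensional classifying space for proper actions, $\uE G$. Thompson's group $F$ shows that some hypothesis is needed \cite{BrGe84}. From the necessary condition $\cd_\QQ G<\infty$ alone, Kropholler obtained a bound on the orders of finite subgroups; see also \cite{LeNu01}.

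\item A group has \emph{periodic cohomology} if cup product with some integral class of positive degree is an isomorphism, for all coefficient modules, in all degrees beyond a fixed one. By work of Adem and Smith \cite{AdSm01}, such a group acts freely on a finite-dimensional complex homotopy equivalent to a sphere. Talelli conjectured that a torsion-free group with periodic cohomology has finite cohomological dimension; see \cite{Tal99}, \cite{Pet07}. This was verified for groups in $\mathbf H\mathfrak F$ \cite{MiTa00}, with further results in \cite{Pet07} and \cite{JoNu08}.
\end{itemize}

\noindent The hypothesis $G\in\mathbf H\mathfrak F$ supplies, from the outset, an action on a finite-dimensional contractible complex with simpler stabilizers. Our main theorem needs no such starting point. Call a $G$-CW complex \emph{proper} if its cell stabilizers are finite, and say that $G$ has \emph{bounded torsion} if the orders of its finite subgroups are bounded.

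\begin{theorem}\label{Th: main}
For every group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ has bounded torsion and a finite-dimensional $\uE G$.
\item $G$ has bounded torsion, and there is a nonempty finite-dimensional proper $G$-CW complex whose integral homology is finitely generated.
\item There are integers $m\geq1$ and $d\geq0$ such that $m\cdot H^{d+1}(G;M)=0$ for every $\ZZ G$-module $M$.
\end{enumerate}
If $G$ is of type $FP_\infty$, they are also equivalent to
\begin{enumerate}
\item[(4)] $\cd_\QQ G<\infty$.
\end{enumerate}
\end{theorem}

Theorem \ref{Th: primary} is a special case. For the problem with which we began, we obtain:

\begin{theorem}\label{Th: QI}
Let $H$ act geometrically on a proper metric AR, and let $G$ be a finitely generated group quasi-isometric to $H$.
\begin{enumerate}
\item $G$ has a finite-dimensional $\uE G$ if and only if $\cd_\QQ G<\infty$.
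\item This is the case if $G$ is amenable, or if $G$ and $H$ act geometrically on a common proper metric space (for example, if they have isomorphic Cayley graphs).
\item Suppose $G$ and $H$ are torsion-free and $\cd_\QQ G<\infty$. Then $K(G,1)$ is finitely dominated and $\cd G=\cd H$. If $Z$ is a $\cZ$-boundary for $H$, then the suspension of $Z$ is a $\cZ$-boundary for $G\times\ZZ$.
\end{enumerate}
\end{theorem}

We do not settle Question A in full, since we cannot remove the rational hypothesis in general. Nor do we make our actions cocompact without the extra factor of $\ZZ$. One statement that needs no rational hypothesis is Theorem \ref{Th: sphere}: a torsion-free group quasi-isometric to a $PD_n$ group has no integral homology above dimension $n$.

The method is to look for an equivariant map from $EG$ to the space of $0$-cycles on a finite-dimensional proper complex $K$. If the cycles have degree $1$, such a map bounds the dimension of $G$. Since the map need only be simplicial, it can be composed with \emph{nonlinear} operations on $0$-cycles, at the cost of replacing $K$ by a symmetric product. That product is again proper and finite-dimensional. A binomial operation converts degree $m$ to degree $1$, and the Frobenius operation removes the obstructions that arise in Talelli's problem.\medskip

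Section \ref{Sec: multisections} introduces these maps, which we call \emph{multisections}, and Section \ref{Sec: SP} constructs the two operations. Sections \ref{Sec: rational} and \ref{Sec: fg} together prove Theorem \ref{Th: main}; the second of them ends with Talelli's conjecture and related consequences. Section \ref{Sec: coarse} returns to quasi-isometries and coarse $\cZ$-structures, and Section \ref{Sec: questions} records what remains open.

\section{Multisections}\label{Sec: multisections}

Throughout, $R$ is a commutative ring, and tensor products of $RG$-modules are taken over $R$ with the diagonal action unless otherwise indicated. Complexes are graded homologically, $M[j]$ is the module $M$ placed in degree $j$, and $D(RG)$ is the derived category. A \emph{proper permutation module} is a direct sum of modules $R[G/F]$ with each $F$ finite.

\begin{definition}
An $RG$-module is \emph{admissible} if it is projective over $RF$ for every finite subgroup $F\leq G$. Let $b_R(G)$ be the supremum of the projective dimensions of the admissible $RG$-modules.
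\end{definition}

The tensor product of an admissible module and a proper permutation module is projective, since $M\otimes R[G/F]\cong RG\otimes_{RF}M$. If the order of every finite subgroup is invertible in $R$, then the admissible modules are those that are projective over $R$, and $b_R(G)=\cd_RG$. In particular, this equality holds for all torsion-free groups.

For a set $X$, let $R[X]$ be the free module on $X$, and let $\eps:R[X]\to R$ be the sum of the coefficients. For a simplicial set $K$ with a $G$-action, $R[K]$ is a simplicial $RG$-module. We write $C(K)$ or $C(K;R)$ for its normalized chain complex, which is the cellular chain complex of the realization of $K$. We call $K$ a \emph{proper complex} if the stabilizer of each simplex is finite. Its dimension is the largest dimension of a nondegenerate simplex.

Let $EG$ be the simplicial set whose set of $n$-simplices is $G^{n+1}$, so that $C(EG)$ is a free resolution of $R$. Let $\uE$ be the simplicial set whose set of $n$-simplices is $S^{n+1}$, where $S$ is the disjoint union of the sets $G/F$ over all finite $F\leq G$. Its $d$-skeleton $\uE_d$ is a proper complex. Each finite subgroup $F$ fixes a vertex of $\uE$, and coning to that vertex shows that $\eps:C(\uE)\to R$ is an $RF$-chain homotopy equivalence.

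\begin{lemma}\label{Lem: comparison}
Let $P$ be a nonnegatively graded complex of proper permutation modules. Let $q:A\to B$ be an $RG$-chain map which is an $RF$-chain homotopy equivalence for every finite $F\leq G$. Then $q$ induces a bijection $[P,A]\to[P,B]$ on homotopy classes of $RG$-chain maps.

In particular, for every proper complex $K$ of dimension at most $d$, there is an augmentation-preserving $RG$-chain map $C(K)\to C(\uE_d)$, and any two are homotopic as maps into $C(\uE_{d+1})$.
\end{lemma}

\begin{proof}
For finite $F$, the mapping cone of $q$ is $RF$-contractible, so its $F$-fixed subcomplex is acyclic. The usual induction on degree, carried out on one basis element of $P$ from each orbit, shows that every chain map from $P$ to a shift of this cone is null-homotopic. This proves the first assertion. For the second, take $q=\eps$ and compare degrees.
\end{proof}

\begin{definition}
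An \emph{$R$-multisection} of a proper complex $K$ is a $G$-equivariant map of simplicial sets $\varphi:EG\to R[K]$. Since $EG$ is connected, $\eps\varphi$ is a constant element of $R$, called the \emph{degree} of $\varphi$.
\end{definition}

A multisection extends uniquely to a map of simplicial $RG$-modules $R[EG]\to R[K]$. By the Dold--Kan correspondence \cite{Dol58}, a multisection of degree $m$ is therefore the same thing as an $RG$-chain map
\[
\varphi_\#:C(EG)\to C(K)\qquad\text{with}\qquad\eps\varphi_\#=m\eps .
\]
Every morphism $R\to C(K)$ in $D(RG)$ is represented by a multisection. We use chain maps to find multisections and to draw conclusions from them, and simplicial maps to modify them.

\begin{example}
If $G$ is finite, the constant map with value $\sum_{g\in G}g$ is a multisection of degree $|G|$ of the $0$-dimensional complex $G$.
\end{example}

\begin{lemma}\label{Lem: degree one}
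If a proper complex $K$ of dimension at most $d$ has an $R$-multisection of degree $1$, then $b_R(G)\leq d$.
\end{lemma}

\begin{proof}
Let $M$ be admissible. Then $M\otimes C(EG)$ is a projective resolution of $M$, and $M\otimes C(K)$ is a complex of projectives augmented over $M$. Choose a chain map $\psi:M\otimes C(K)\to M\otimes C(EG)$ over $M$. The map $\psi\circ(1\otimes\varphi_\#)$ lifts the identity of $M$, so it is homotopic to the identity. It vanishes in degrees above $d$. Hence $\Ext^i_{RG}(M,-)=0$ for $i>d$.
\end{proof}

\begin{lemma}\label{Lem: exponent}
If $m\cdot H^{d+1}(G;M)=0$ for every $\ZZ G$-module $M$, then the $d$-skeleton of $EG$ has a $\ZZ$-multisection of degree $m$.
\end{lemma}

\begin{proof}
Write $C=C(EG;\ZZ)$ and $B=\partial C_{d+1}$. The map $\partial:C_{d+1}\to B$ is a cocycle, so $m\partial=r\partial$ for some $\ZZ G$-map $r:C_d\to B$. Let $\varphi_\#$ be multiplication by $m$ below degree $d$, the map $m-r$ in degree $d$, and zero above degree $d$. Since $(m-r)\partial=0$ and $r$ takes values in boundaries, this is a chain map with $\eps\varphi_\#=m\eps$.
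\end{proof}

The next lemma is Serre's construction \cite{Ser71}, restated for multisections.

\begin{lemma}\label{Lem: finite index}
Let $H\leq G$ have finite index. If some finite-dimensional proper $H$-complex has an $R$-multisection of degree $1$, then so does some finite-dimensional proper $G$-complex.
\end{lemma}

\begin{proof}
Let $K$ be the given complex. Precomposing its multisection with an $H$-map $EG\to EH$, we obtain an $H$-map $\varphi:EG\to R[K]$ with $\eps\varphi=1$. Let $K'$ be the simplicial set of $H$-maps $f:G\to K$, with $(\gamma f)(g)=f(g\gamma)$. An element of $H$ that fixes $f$ also fixes $f(1)$, so $K'$ is proper. Evaluation at right coset representatives $g_1,\dots,g_n$ identifies $K'$ with $K^n$. Define
\[
\Phi(x)=\varphi(g_1x)\otimes\cdots\otimes\varphi(g_nx)\in R[K^n].
\]
This is a simplicial map with $\eps\Phi=1$. The coefficient of $f$ in $\Phi(x)$ is the product, over the cosets $Hg$, of the coefficient of $f(g)$ in $\varphi(gx)$. Each factor depends only on the coset, so $\Phi$ is $G$-equivariant.
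\end{proof}

\section{Two operations on symmetric products}\label{Sec: SP}

For a set $X$, let $\SP^mX$ be the quotient of $X^m$ by the symmetric group. We identify $R[\SP^mX]$ with the module of homogeneous polynomials of degree $m$ in the commuting variables $x\in X$. For a simplicial set $K$, apply $\SP^m$ in each dimension.

\begin{lemma}
If $K$ is a proper complex of dimension at most $d$ and $m\geq1$, then $K^m$ and $\SP^mK$ are proper complexes of dimension at most $md$.
\end{lemma}

\begin{proof}
Every simplex of $K^m$ of dimension above $md$ is degenerate, and the same is then true in the quotient. The stabilizer of an ordered or unordered $m$-tuple of simplices has a finite index subgroup fixing each entry.
\end{proof}

\begin{proposition}[The binomial operation]\label{Prop: binomial}
If $K$ has a $\ZZ$-multisection of degree $m\geq1$, then $\SP^mK$ has a $\ZZ$-multisection of degree $1$.
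\end{proposition}

\begin{proof}
For a set $X$ and $c=\sum n_xx\in\ZZ[X]$, let $\lambda^m(c)\in\ZZ[\SP^mX]$ be the homogeneous part of degree $m$ of the power series
\[
\prod_{x\in X}(1+x)^{n_x}.
\]
The product is finite, and it has integer coefficients even when some $n_x$ are negative. For a map of sets $f:X\to X'$, substituting $f(x)$ for $x$ turns this series into the series associated with $f_*c$. Thus $\lambda^m$ is natural in $X$. It consequently commutes with face maps, degeneracies and the action of $G$, and defines an equivariant map of simplicial sets
\[
\lambda^m:\ZZ[K]\to\ZZ[\SP^mK].
\]
Naturality for the map from $X$ to a point gives $\eps\lambda^m(c)=\binom{\eps(c)}{m}$. So if $\varphi$ has degree $m$, then $\lambda^m\circ\varphi$ has degree $\binom mm=1$.
\end{proof}

\begin{corollary}\label{Cor: md}
If $m\geq 1$ and $m\cdot H^{d+1}(G;M)=0$ for every $\ZZ G$-module $M$, then $b_\ZZ(G)\leq md$. If $G$ is also torsion-free, then $\cd G\leq md$.
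\end{corollary}

\begin{proof}
Apply Lemma \ref{Lem: exponent}, Proposition \ref{Prop: binomial} and Lemma \ref{Lem: degree one}, in that order.
\end{proof}

For the second operation, fix a prime $p$ and let $k=\FF_p$. Given a complex $N$ of $kG$-modules, define
\[
L_j(N)=\varinjlim_d\ \Hom_{D(kG)}\bigl(k[j],\,N\otimes C(\uE_d)\bigr).
\]
Distinguished triangles give long exact sequences in $L_*$, and $L_j(N[s])=L_{j-s}(N)$. The augmentation gives a natural map
\[
\eps_*:L_j(N)\to\Hom_{D(kG)}(k[j],N).
\]
Note that $\eps_*:L_0(k)\to k$ is onto exactly when some $\uE_d$ has a $k$-multisection of degree $1$.

\begin{proposition}[The Frobenius operation]\label{Prop: Frobenius}
For every group $G$, we have $L_j(k)=0$ when $j>0$, and $\eps_*:L_0(k)\to k$ is injective.
\end{proposition}

\begin{proof}
Put $K=\uE_d$, and let $f:k[j]\to C(K)$ be a morphism in $D(kG)$. Assume that $j>0$, or that $j=0$ and $\eps f=0$. We show that $\iota f=0$, where $\iota:C(K)\to C(\uE_{pd+1})$ is the inclusion.

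Let $W=S^j\wedge EG_+$, where $G$ acts trivially on the simplicial sphere $S^j$. The reduced chain complex $\widetilde C(W)$ is a free resolution of $k[j]$, so $f$ is represented by a chain map $\widetilde C(W)\to C(K)$. By Dold--Kan, this is the chain map $\varphi_\#$ associated with a $G$-map $\varphi:W\to k[K]$ that takes the base point to $0$. We have $\eps\varphi=0$: for $j>0$ because $W$ is connected, and for $j=0$ by assumption.

Define a pointed $G$-map of simplicial sets
\[
\Phi:W\to k[K^p],\qquad\Phi(w)=\varphi(w)^{\otimes p}.
\]
Let $q:K^p\to K$ be the first projection, $\pi:K^p\to\SP^pK$ the quotient map, and $\Delta:K\to\SP^pK$ the diagonal. For $c=\sum a_xx$ with $a_x\in\FF_p$, we have
\[
q_*(c^{\otimes p})=\eps(c)^{p-1}c
\qquad\text{and}\qquad
\pi_*(c^{\otimes p})=\Bigl(\sum a_xx\Bigr)^p=\sum a_xx^p=\Delta_*c .
\]
Therefore
\begin{equation}\label{Eq: Frobenius}
q_*\Phi_\#=0\qquad\text{and}\qquad\pi_*\Phi_\#=\Delta_*\varphi_\# .
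\end{equation}
Lemma \ref{Lem: comparison} gives an augmentation-preserving chain map $\rho:C(\SP^pK)\to C(\uE_{pd+1})$. Applied to $K$ and to $K^p$, it also gives $\rho\Delta_*\simeq\iota$ and $\rho\pi_*\simeq\iota q_*$. By \eqref{Eq: Frobenius},
\[
\iota\varphi_\#\ \simeq\ \rho\Delta_*\varphi_\#\ =\ \rho\pi_*\Phi_\#\ \simeq\ \iota q_*\Phi_\#\ =\ 0 .\qedhere
\]
\end{proof}

\begin{remark}
Both arguments have precedents. Applying nonadditive functors to simplicial modules goes back to Dold \cite{Dol58}. For finite groups, the binomial operation is the passage to subsets in Wielandt's proof of Sylow's theorem. Proposition \ref{Prop: Frobenius} is modeled on the fact that Frobenius annihilates the higher homotopy groups of a simplicial commutative $\FF_p$-algebra; see \cite[\S11]{BhSc17}. For torsion-free $G$, it says that the complete cohomology $\widehat H^i(G;\FF_p)$ of \cite{Mis94} vanishes for $i<0$.
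\end{remark}

\section{From rational to integral dimension}\label{Sec: rational}

Here we prove the equivalence of conditions (1), (3) and (4) of Theorem \ref{Th: main}. To accommodate torsion we use the following theorem of L\"uck \cite[Theorem 1.10]{Luc00}, which builds on \cite{KrMi98}. For a finite subgroup $F\leq G$, write $W_F=N_G(F)/F$.

\begin{theorem}[L\"uck]\label{Th: Lueck}
Suppose $G$ has bounded torsion, and there is an integer $b$ such that $b_\ZZ(W_F)\leq b$ for every finite subgroup $F$, including the trivial one. Then $G$ has a finite-dimensional $\uE G$.
\end{theorem}

\begin{theorem}\label{Th: exponent}
A group $G$ has bounded torsion and a finite-dimensional $\uE G$ if and only if $m\cdot H^{d+1}(G;-)=0$ for some $m\geq1$ and $d\geq0$.
\end{theorem}

\begin{proof}
Suppose $\uE G$ has a model of dimension $d$, and let $q$ be a common multiple of the orders of the finite subgroups. There is a spectral sequence converging to $H^*(G;M)$ with $E_1^{a,b}=\prod H^b(G_\sigma;M)$, the product being taken over orbits of $a$-cells $\sigma$. In total degree $d+1$ at most $d+1$ terms are nonzero. Each has $b\geq1$, and so is annihilated by $q$. Thus $m=q^{d+1}$ works.

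Conversely, suppose $m\cdot H^{d+1}(G;-)=0$. By Shapiro's Lemma, the same holds for every subgroup. If $F$ is finite, dimension shifting provides a module with $H^{d+1}(F;M)\cong\widehat H^0(F;\ZZ)=\ZZ/|F|$. So $|F|$ divides $m$.

Now let $M$ be a $\ZZ W_F$-module, and consider the Lyndon--Hochschild--Serre spectral sequence for $F\trianglelefteq N_G(F)$. The kernel of the inflation map
\[
H^{d+1}(W_F;M)\to H^{d+1}(N_G(F);M)
\]
is filtered by the images of $d$ differentials. Each of these originates in a subquotient of some $H^a(W_F;H^b(F;M))$ with $b\geq1$, a group annihilated by $m$. Hence $m^{d+1}$ annihilates $H^{d+1}(W_F;-)$. By Corollary \ref{Cor: md}, $b_\ZZ(W_F)\leq dm^{d+1}$ for every $F$, and Theorem \ref{Th: Lueck} applies.
\end{proof}

A group with a finite-dimensional $\uE G$ clearly has finite rational cohomological dimension. The converse needs less than $FP_\infty$.

\begin{theorem}\label{Th: rational}
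If $\cd_\QQ G\leq d$ and $G$ is of type $FP_d$, then $G$ has bounded torsion and a finite-dimensional $\uE G$.
\end{theorem}

\begin{proof}
Let $P$ be a free $\ZZ G$-resolution of $\ZZ$ with $P_d$ finitely generated, and put $B=\partial P_{d+1}$. Since $H^{d+1}(G;B\otimes\QQ)=0$, there is a $\ZZ G$-map $r:P_d\to B\otimes\QQ$ with $r\partial=\partial$. By finite generation, $mr$ takes values in $B$ for some $m\geq1$. Every cocycle $P_{d+1}\to M$ has the form $c\,\partial$ with $c:B\to M$, and $m\,c\,\partial=c\,(mr)\,\partial$ is a coboundary. Now apply Theorem \ref{Th: exponent}.
\end{proof}

\begin{corollary}\label{Cor: FP}
A torsion-free group of type $FP_\infty$ with finite rational cohomological dimension is of type $FP$.
\end{corollary}

\begin{proof}
It has finite cohomological dimension, so \cite[VIII.6.1]{Bro82} applies.
\end{proof}

\begin{remark}
For torsion-free groups, Corollary \ref{Cor: md} makes Theorem \ref{Th: Lueck} unnecessary. Some loss of dimension is unavoidable: Bestvina and Mess \cite{BeMe91} describe Type F groups with $\cd_\QQ G=2$ and $\cd G=3$.
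\end{remark}

\section{Actions on complexes with finitely generated homology}\label{Sec: fg}

Condition (1) of Theorem \ref{Th: main} obviously implies condition (2). We prove the converse by treating coefficients in $\FF_p$, $\QQ$ and $\ZZ$ in turn. Throughout this section, $Y$ is a nonempty proper $G$-CW complex of finite dimension $n$, and $C(Y)$ is its cellular chain complex. We first observe that, over a field, any bound on dimension improves to a uniform one.

\begin{lemma}\label{Lem: bound}
Let $k$ be a field such that $H_*(Y;k)$ is finite-dimensional. If $b_k(G)$ is finite, then $b_k(G)\leq n$.
\end{lemma}

\begin{proof}
Let $c=b_k(G)$. Choose an admissible module $M$ and a module $M'$ with $\Ext^c_{kG}(M,M')\neq0$. Let $V=H_t(Y;k)$ be the highest nonzero homology group. Since $M\otimes C(Y)$ is a complex of projectives of length at most $n$, there is a spectral sequence with
\[
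E_2^{a,b}=\Ext^a_{kG}\bigl(M\otimes H_b(Y;k),\,M'\otimes V\bigr)
\]
whose abutment vanishes above degree $n$. Each $M\otimes H_b(Y;k)$ is admissible, so $E_2^{a,b}=0$ if $a>c$ or $b>t$. The term $E_2^{c,t}=\Ext^c_{kG}(M,M'\otimes V\otimes V^*)$ therefore survives. As $\pd M\leq c$, the evaluation $V\otimes V^*\to k$ maps this term onto $\Ext^c_{kG}(M,M')$. It follows that $c+t\leq n$.
\end{proof}

\subsection{Coefficients in $\FF_p$}

\begin{theorem}\label{Th: mod p}
If $H_*(Y;\FF_p)$ is finite-dimensional, then $b_{\FF_p}(G)\leq n$.
\end{theorem}

\begin{proof}
Let $k=\FF_p$. By Lemmas \ref{Lem: degree one} and \ref{Lem: bound}, it suffices to find a finite-dimensional proper complex with a $k$-multisection of degree $1$. By Lemma \ref{Lem: finite index} we may pass to a finite index subgroup, and so assume that $G$ acts trivially on the finite group $H_*(Y;k)$.

Put $P=C(Y;k)$, and let $V=H_t(P)$ be its highest nonzero homology group. Truncation gives a distinguished triangle $V[t]\to P\to N\to V[t+1]$, where $N$ is obtained by finitely many extensions from complexes $k[s]$ with $s<t$. Consider the commutative square
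\[
\begin{array}{ccc}
L_t(V[t]) & \longrightarrow & L_t(P)\\[3pt]
\downarrow & & \downarrow\\[3pt]
\Hom_{D(kG)}(k[t],V[t]) & \longrightarrow & \Hom_{D(kG)}(k[t],P)
\end{array}
\]
whose vertical maps are $\eps_*$.

\begin{itemize}
\item The top map is onto. Indeed, Proposition \ref{Prop: Frobenius} gives $L_t(k[s])=L_{t-s}(k)=0$ for $s<t$, and hence $L_t(N)=0$.
\item The bottom map is an isomorphism, because $N$ has no homology in degrees $t$ and above.
\item The right-hand map is onto. By Lemma \ref{Lem: comparison}, $1\otimes\eps:P\otimes C(\uE)\to P$ has a right homotopy inverse, and for degree reasons its image lies in $P\otimes C(\uE_n)$.
\end{itemize}

\noindent So the left-hand map is onto. Since $V$ is a nonzero finite direct sum of copies of $k$, the map $\eps_*:L_0(k)\to k$ is onto. This gives the required multisection.
\end{proof}

\subsection{Rational coefficients}

There is no Frobenius operation over $\QQ$. Instead we use the integrality of the obstruction, together with the result at a single prime.

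\begin{theorem}\label{Th: Q}
Suppose $H_*(Y;\ZZ)$ is finitely generated and, for some prime $p$, $G$ has no element of order $p$. Then $\cd_\QQ G\leq n$.
\end{theorem}

\begin{proof}
By Theorem \ref{Th: mod p}, $\cd_{\FF_p}G=b_{\FF_p}(G)\leq n$.

Let $J$ be the augmented integral chain complex of $Y$, regraded so that $J_0=\ZZ$ and $J_{i+1}=C_i(Y)$. Put
\[
A=J^{\otimes(n+1)}\qquad\text{and}\qquad A^*=\Hom_\ZZ(A,\ZZ),
\]
and let $\theta:\ZZ\to A$ be the inclusion of $A_0$. The complex $J$ is a bounded complex of free abelian groups with finitely generated homology. So $J$, and therefore $A$, is homotopy equivalent over $\ZZ$ to a bounded complex of finitely generated free abelian groups. Consequently the natural equivariant maps
\[
A^*\otimes\FF_p\to\Hom_\ZZ(A,\FF_p)\qquad\text{and}\qquad A\otimes\QQ\to\Hom_\ZZ(A^*,\QQ)
\]
are quasi-isomorphisms.

Since $Y$ is nonempty, the homology of $J\otimes\FF_p$ lies in degrees at least $1$. By the K\"unneth formula and the first quasi-isomorphism, the homology of $A^*\otimes\FF_p$ lies in degrees at most $-n-1$. As $\cd_{\FF_p}G\leq n$, the hyperhomology group $H_0(G;A^*\otimes\FF_p)$ is zero. The terms of $A^*$ are torsion-free, so the coefficient sequence shows that $H_0(G;A^*)$ is $p$-divisible. The homomorphism
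\[
\alpha:H_0(G;A^*)\to H_0(G;\ZZ)=\ZZ
\]
induced by the dual of $\theta$ must then be zero.

The second quasi-isomorphism and tensor--Hom adjunction give
\[
\Hom_{D(\QQ G)}(\QQ,A\otimes\QQ)\cong H^0\bigl(G;\Hom_\ZZ(A^*,\QQ)\bigr)\cong\Hom_\ZZ\bigl(H_0(G;A^*),\QQ\bigr),
\]
and $\theta\otimes\QQ$ corresponds to $\alpha$. Hence $\theta\otimes\QQ$ is zero in $D(\QQ G)$. It follows that $\QQ$ is a retract, in that category, of $\bigl((A/A_0)\otimes\QQ\bigr)[-1]$. Every term of $A/A_0$ is a proper permutation module, so this is a bounded complex of projective $\QQ G$-modules. Thus $\cd_\QQ G$ is finite, and Lemma \ref{Lem: bound} gives the bound.
\end{proof}

\subsection{Integral coefficients}

\begin{lemma}\label{Lem: fields}
If $\cd_\QQ G\leq n$ and $b_{\FF_p}(G)\leq n$ for every prime $p$, then $b_\ZZ(G)\leq n+1$.
\end{lemma}

\begin{proof}
Let $M$ be an admissible $\ZZ G$-module. It is free abelian, and $M/pM$ is an admissible $\FF_pG$-module. The modules $\QQ G$ and $\FF_pG$ have projective dimension at most $1$ over $\ZZ G$. So $M\otimes\QQ$ and every $M/pM$ have projective dimension at most $n+1$ over $\ZZ G$. The module $M\otimes(\QQ/\ZZ)$ is the union of an increasing sequence of submodules, starting at $0$, whose successive quotients have the form $M/pM$. By Auslander's lemma \cite[Proposition 3]{Aus55}, it satisfies the same bound. The exact sequence $0\to M\to M\otimes\QQ\to M\otimes(\QQ/\ZZ)\to0$ gives $\pd M\leq n+1$.
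\end{proof}

Theorem \ref{Th: primary}(2) follows at once from the last three results. The next theorem completes the proof of Theorem \ref{Th: main}.

\begin{theorem}\label{Th: fg}
If $G$ has bounded torsion and $H_*(Y;\ZZ)$ is finitely generated, then $G$ has a finite-dimensional $\uE G$. If, in addition, $G$ and the highest nonzero homology group $H_t(Y;\ZZ)$ are both torsion-free, then $\cd G\leq n-t$.
\end{theorem}

\begin{proof}
Theorem \ref{Th: Q} gives $\cd_\QQ G\leq n$. Let $F\leq G$ be finite. Inflation from $W_F$ to $N_G(F)$ is an isomorphism on cohomology with coefficients in any $\QQ W_F$-module, so $\cd_\QQ W_F\leq n$.

The quotient $Y/F$ is a proper $W_F$-CW complex of dimension $n$, and $H_*(Y/F;\FF_p)$ is finite-dimensional for every $p$. This last fact is classical: the transfer reduces it to a Sylow $p$-subgroup of $F$, a central series reduces it to a group of order $p$, and that case follows from the Smith exact sequences \cite[Chapter III]{Bre72}. Theorem \ref{Th: mod p} and Lemma \ref{Lem: fields} now give $b_\ZZ(W_F)\leq n+1$, so Theorem \ref{Th: Lueck} applies.

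For the second assertion, let $c=\cd G<\infty$, choose $M$ with $H^c(G;M)\neq0$, and put $V=H_t(Y;\ZZ)$. The groups $H^b(Y;V\otimes M)$ vanish for $b>t$, and $H^t(Y;V\otimes M)$ maps equivariantly onto $V^*\otimes V\otimes M$, hence onto $M$. So in the spectral sequence
\[
H^a\bigl(G;H^b(Y;V\otimes M)\bigr)\Longrightarrow H^{a+b}(Y/G;V\otimes M),
\]
the term with $(a,b)=(c,t)$ is nonzero and survives. Thus $c+t\leq n$.
\end{proof}

\subsection{Periodic cohomology and other consequences}

\begin{corollary}[Talelli's conjecture]
Every torsion-free group with periodic cohomology has finite cohomological dimension. Every group with periodic cohomology and bounded torsion has a finite-dimensional $\uE G$.
\end{corollary}

\begin{proof}
Adem and Smith \cite{AdSm01} show that a group with periodic cohomology acts freely on a finite-dimensional CW complex homotopy equivalent to a sphere. Apply Theorem \ref{Th: fg}.
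\end{proof}

\begin{corollary}
Let $N$ be a closed connected orientable manifold. If a torsion-free group $G$ acts freely and properly on $N\times\RR^r$, then $\cd G\leq r$.
\end{corollary}

\begin{proof}
The quotient manifold is homotopy equivalent to a finite-dimensional CW complex, and its cohomology with local coefficients vanishes above degree $\dim N+r$. Apply Theorem \ref{Th: fg}, and the last paragraph of its proof, to the $G$-cover of that complex.
\end{proof}

\begin{corollary}
Let $\Gamma$ have finite cohomological dimension, and let $N\trianglelefteq\Gamma$ have finitely generated integral homology, as it does when $N$ is of type $FP$. If $\Gamma/N$ is torsion-free, then it has finite cohomological dimension.
\end{corollary}

\begin{proof}
Let $Y$ be the cover of a finite-dimensional $K(\Gamma,1)$ corresponding to $N$.
\end{proof}

\section{Applications to coarse $\cZ$-structures}\label{Sec: coarse}

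Following \cite{GuMo23}, a \emph{model geometry} is a proper metric AR $X$ whose isometry group acts cocompactly. A \emph{coarse $\cZ$-structure} on a finitely generated group $G$ consists of a coarse equivalence from $G$ to a model geometry $X$, together with a $\cZ$-compactification $\overline X=X\sqcup Z$ in which uniformly bounded subsets of $X$ become small near $Z$. The space $Z$ is a \emph{coarse $\cZ$-boundary} for $G$. We need three of their results:

\begin{itemize}
\item[i)] if $G$ acts geometrically on a proper metric AR, and $Z$ is a coarse $\cZ$-boundary for a group quasi-isometric to $G$, then $Z$ is a $\cZ$-boundary for $G$ \cite[\S5]{GuMo23};
\item[ii)] $H^{i+1}(G;\ZZ G)$ is isomorphic to the $i$th reduced \v Cech cohomology group of $Z$ \cite[\S6]{GuMo23}; and
\item[iii)] $\dim Z$ is the highest degree in which that cohomology is nonzero \cite[\S6]{GuMo23}.
\end{itemize}

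\subsection{From coarse models to finite-dimensional models}

The first lemma is standard.

\begin{lemma}\label{Lem: finiteness}
A finitely generated group $G$ that is coarsely equivalent to a model geometry $X$ is of type $F_\infty$. If $G$ acts geometrically on $X$, then also $\cd_\QQ G<\infty$.
\end{lemma}

\begin{proof}
Model geometries are uniformly contractible \cite[\S3]{GuMo23}. So the coarse equivalence extends over any Rips complex $P_r(G)$, with uniformly bounded images of simplices. A partition of unity gives a continuous coarse inverse $X\to P_s(G)$. The composite is at bounded distance from the inclusion, and so is homotopic to it in a larger Rips complex. Thus each $P_r(G)$ is null-homotopic in some $P_{r'}(G)$, and Brown's criterion \cite{Bro87} gives type $F_\infty$.

If $G$ acts geometrically, the map $X\to P_s(G)$ can be chosen equivariant. As $X$ is acyclic, $\QQ$ is then a retract in $D(\QQ G)$ of the chain complex of $P_s(G)$, which is a bounded complex of projectives.
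\end{proof}

\begin{theorem}\label{Th: coarse}
Let $Z$ be a coarse $\cZ$-boundary for $G$. Then $G$ acts properly on a finite-dimensional contractible complex if and only if $\cd_\QQ G<\infty$. If this holds and $G$ is torsion-free, then
\begin{enumerate}
\item $K(G,1)$ is finitely dominated and $\cd G=\dim Z+1$; and
\item $Z$ is a $\cZ$-boundary for $G$ if and only if the Wall finiteness obstruction of $K(G,1)$ vanishes.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{Lem: finiteness} and Theorem \ref{Th: rational}. In the torsion-free case, $G$ is finitely presented and of type $FP$ by Corollary \ref{Cor: FP}. So $K(G,1)$ is finitely dominated, and $\cd G$ is the highest degree in which $H^*(G;\ZZ G)$ is nonzero \cite[VIII.6--7]{Bro82}. Facts ii) and iii) identify that degree as $\dim Z+1$.

The Wall obstruction vanishes exactly when $G$ is of Type F \cite{Wal65}. In that case i) applies. Conversely, a torsion-free group with a $\cZ$-structure is of Type F \cite[\S4]{GuMo23}.
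\end{proof}

The rational hypothesis can often be verified by averaging. The idea is due to Shalom \cite{Sha04} and Sauer \cite{Sau06}, and we include a proof in the form that we need.

\begin{lemma}\label{Lem: coupling}
Suppose countable groups $G$ and $H$ have commuting proper cocompact actions on a locally compact Hausdorff space $\Sigma$, preserving a nonzero Radon measure. Then $\cd_\QQ G=\cd_\QQ H$.
\end{lemma}

\begin{proof}
Let $A$ be the space of compactly supported continuous real functions on $\Sigma$. Choose a \emph{cutoff} for $G$, that is, a nonnegative $\chi\in A$ with $\sum_gg\chi=1$. The map
\[
f\mapsto\sum_gg\otimes(\chi\cdot g^{-1}f)
\]
splits the action map from the free module $\RR G\otimes_\RR A$ onto $A$. So $A$ is projective over $\RR G$, and likewise over $\RR H$. Tensoring $A$ over $\RR H$ with a projective resolution of $\RR$ shows that the module of coinvariants $A_H$ has projective dimension at most $\cd_\QQ H$ over $\RR G$.

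Any two cutoffs $\psi,\psi'$ for $H$ agree in $A_H$, since $\psi=\sum_h\psi\cdot h\psi'$ and $\psi'=\sum_h(h^{-1}\psi)\cdot\psi'$. Their common class is therefore fixed by $G$. Integration defines a $G$-map $A_H\to\RR$ that is nonzero on this class. Hence $\RR$ is a direct summand of $A_H$, and $\cd_\QQ G=\cd_\RR G\leq\cd_\QQ H$. The reverse inequality follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th: QI}]
The group $G$ is coarsely equivalent to the model geometry on which $H$ acts. So (1) follows from Lemma \ref{Lem: finiteness} and Theorem \ref{Th: main}.

For (2), we know that $\cd_\QQ H<\infty$, so it suffices to find a space $\Sigma$ as in Lemma \ref{Lem: coupling}. By Gromov's criterion \cite[0.2.C]{Gro93}, $G$ and $H$ have commuting proper cocompact actions on some nonempty locally compact space $\Sigma$. If $G$ is amenable, it preserves a probability measure on the compact space $\Sigma/H$, and summation over $H$ lifts this to an invariant measure on $\Sigma$. If instead $G$ and $H$ act geometrically on a proper metric space $X$, let $\Sigma=\operatorname{Isom}(X)$, with $G$ acting on the left and $H$ on the right. This locally compact group contains a lattice, so its Haar measure is bi-invariant.

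For (3), the space $K(G,1)$ is finitely dominated as in Theorem \ref{Th: coarse}. Quasi-isometric groups whose cohomological dimensions are both finite have the same cohomological dimension \cite{Sau06}. The product of a finitely dominated complex with a circle has finite homotopy type \cite{Mat65}, so $G\times\ZZ$ is of Type F. Now suppose $Z$ is a $\cZ$-boundary for $H$. Since $H$ is of Type F, facts i) and iii) allow us to take the $\cZ$-structure to be finite-dimensional. By Tirel's product theorem \cite{Tir11}, the join $Z*S^0$ is a $\cZ$-boundary for $H\times\ZZ$. By i), it is also one for $G\times\ZZ$.
\end{proof}

\subsection{Spherical boundaries}

Our last result makes no assumption on rational dimension. By Lemma \ref{Lem: finiteness} and ii), it applies to every torsion-free group with a coarse $\cZ$-boundary having the \v Cech cohomology of $S^{n-1}$. It also applies to every torsion-free group quasi-isometric to a $PD_n$ group, since type $FP_\infty$ and the groups $H^*(G;\ZZ G)$ are quasi-isometry invariants \cite{Alo94}, \cite[Chapter 5]{Roe03}.

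\begin{theorem}\label{Th: sphere}
Let $G$ be torsion-free and of type $FP_\infty$. Suppose $H^n(G;\ZZ G)\cong\ZZ$ and $H^i(G;\ZZ G)=0$ for $i\neq n$. Then $H_i(G;\ZZ)=0$ for all $i>n$. Moreover, $G$ is a $PD_n$ group if and only if $H_n(G;\FF_2)\neq0$.
\end{theorem}

\begin{proof}
Let $w:G\to\{\pm1\}$ describe the action on $H^n(G;\ZZ G)$. Let $P$ be a resolution of $\ZZ$ by finitely generated free $\ZZ G$-modules, so that $P^\vee=\Hom_{\ZZ G}(P,\ZZ G)$ is quasi-isomorphic to $\ZZ^w[-n]$. Since $G$ is torsion-free, $\uE=EG$, and each $C(\uE_d;\ZZ)$ is a bounded complex of free modules. Hence
\[
U:=\varinjlim_d\Hom_{\ZZ G}\bigl(P,C(\uE_d)\bigr)=\varinjlim_dP^\vee\otimes_{\ZZ G}C(\uE_d)\simeq\ZZ^w[-n]\otimes_{\ZZ G}C(EG).
\]
The terms of $U$ are torsion-free, and reduction modulo $p$ gives
\[
L_j(\FF_p)=H_j(U\otimes\FF_p)\cong H_{n+j}(G;\FF_p^w).
\]
By Proposition \ref{Prop: Frobenius}, $H_i(G;\FF_p^w)=0$ for $i>n$. For $p=2$ there is no twisting. For odd $p$, apply the same argument to $\ker w$ and use the transfer. In either case $H_i(G;\FF_p)=0$ for $i>n$. Since $H_i(G;\ZZ)$ is finitely generated, it vanishes too.

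A $PD_n$ group has $H_n(G;\FF_2)\neq0$. Conversely, suppose $L_0(\FF_2)=H_n(G;\FF_2)$ is nonzero. Proposition \ref{Prop: Frobenius} gives an $\FF_2$-multisection of degree $1$, so $\cd_{\FF_2}G<\infty$. Then $P\otimes\FF_2$ is homotopy equivalent to a bounded complex of projectives, and so the augmentation
\[
\nu:U\to\Hom_{\ZZ G}(P,\ZZ)
\]
is a quasi-isomorphism modulo $2$. The homology groups of the cone of $\nu$ are finitely generated, so they must be finite. Thus some positive integer lies in the image of $H_0(U)\to H^0(G;\ZZ)=\ZZ$. In other words, some $\uE_d$ has a $\ZZ$-multisection of positive degree. By Proposition \ref{Prop: binomial} and Lemma \ref{Lem: degree one}, $\cd G<\infty$. So $G$ is of type $FP$, and the hypothesis on $H^*(G;\ZZ G)$ makes it a $PD_n$ group \cite[VIII.10]{Bro82}.
\end{proof}

\section{Open questions}\label{Sec: questions}

In view of Theorems \ref{Th: QI} and \ref{Th: coarse}, a positive answer to the following would settle Question A.

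\begin{question}
Does every finitely generated group that is coarsely equivalent to a model geometry have finite rational cohomological dimension? What if it has a coarse $\cZ$-boundary?
\end{question}

Theorem \ref{Th: sphere} reduces the manifold case to a single homology group.

\begin{question}
Let $G$ be torsion-free and quasi-isometric to the fundamental group of a closed aspherical $n$-manifold. Is $H_n(G;\FF_2)$ nonzero?
\end{question}

Theorem \ref{Th: mod p} places no restriction on torsion, while our passage to rational coefficients does.

\begin{question}
Does Theorem \ref{Th: Q} remain true when $G$ has elements of every prime order?
\end{question}

\end{document}
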